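\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheoremstyle{thm}{}{}{\itshape}{}{\bfseries}{. ---}{0.5em}{}
\newtheoremstyle{dfn}{}{}{}{}{\bfseries}{. ---}{0.5em}{}
\swapnumbers
\theoremstyle{thm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\theoremstyle{dfn}
\newtheorem{dfn}[subsubsection]{Definition}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{subsubsection}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\ms}[1]{\mathscr{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\dd}[1]{[\![#1]\!]}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
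\newcommand{\gr}{\operatorname{gr}}

\begin{document}
\title[Monodromy of families of hypersurfaces]
{Monodromy of families of hypersurfaces and the non-density of special
subvarieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a positive characteristic analogue of the non-density theorem of
Baldi, Klingler and Ullmo. For hypersurfaces of dimension $n$, degree $d$ and
Hodge level at least three over $\overline{\mb{F}}_p$, there is a dense open
subset of the parameter space such that every non-isotrivial family meeting it
has maximal $\ell$-adic monodromy. The only case left out is that where $p$
divides $d$ and $d$ divides $n+2$. The proof passes to the crystalline
companion, and replaces the Ax--Schanuel theorem by a transversality theorem
for Serre--Tate coordinates. We deduce the Tate conjecture for all
non-isotrivial members of this open subset over finitely generated fields.
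\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
In his work on weights \cite{De1}, P. Deligne determined the monodromy of the
universal family of smooth hypersurfaces of dimension $n$ and degree $d$. Apart
from quadrics and cubic surfaces, the algebraic monodromy group is the whole
symplectic or orthogonal group of the primitive cohomology. Call a subvariety
of the parameter space {\em special} if it has positive dimension in moduli and
its monodromy group has smaller dimension. For complex surfaces of degree at
least four, special subvarieties are dense, as the Noether--Lefschetz loci
show. G. Baldi, B. Klingler and E. Ullmo discovered that higher dimensions
behave in the opposite way:

\begin{thm*}[\cite{BKU}]
Assume that $n\geq3$, $d\geq5$ and $(n,d)\neq(4,5)$. Over $\mb{C}$, the union
of the special subvarieties is not Zariski dense.
\end{thm*}

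The statement makes sense in characteristic $p$ with $\ell$-adic monodromy. The
proof does not carry over, because it depends on the Ax--Schanuel theorem for
period maps \cite{BT}. Nor can one lift the problem, since a special subvariety
in characteristic $p$ has no reason to lift to a special subvariety. The
closest earlier result known to us is due to D. Urbanik \cite{Ur}. Starting
from the complex theory, he obtained a non-density criterion for ordinary loci
in a family over a ring of integers. This gives information in all but finitely
many characteristics. For ordinary Shimura varieties, related questions were
studied by C.-L. Chai \cite{Ch1} and R. Jiang \cite{Ji}.

In this paper we prove the analogue over $\overline{\mb{F}}_p$ for a given
prime $p$, however small (Theorem \ref{main}). It holds whenever the Hodge
level $n-2\lfloor(n+1)/d\rfloor$ is at least three, which includes the range
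above, unless $p\mid d$ and $d\mid n+2$. In particular, it holds in every
characteristic for hypersurfaces of general type of dimension at least three.
Consequently, outside one proper closed subset of the parameter space,
{\em every} non-isotrivial hypersurface over a finitely generated field
satisfies the Tate conjecture (Corollary \ref{tate}). We prove non-density
only. The finer statement of \cite{BKU}, that the Hodge locus of positive
period dimension is itself closed, is not addressed here.

Our first step is to replace the $\ell$-adic sheaf by its crystalline
companion. The two have monodromy groups of the same dimension, by a theorem of
M. D'Addezio \cite{DA1} which rests on T. Abe's Langlands correspondence for
isocrystals \cite{Ab}. At an ordinary point, the extensions between consecutive
slopes define a map from the formal neighborhood to a formal torus, and a
family with small monodromy is sent into a subtorus. This link between
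monodromy and subtori goes back to \cite{Ch1}; see also \cite{DvH}. An estimate
on graded Lie algebras, which plays the part of the level criterion of
\cite{BKU}, shows that the codimension of the subtorus is at least the number
of moduli. It remains to prove that, at the points of some dense open subset,
no subtorus has an excess intersection with the formal neighborhood.
\medskip

This is Theorem \ref{trans}, the main new ingredient. The subtori are
parametrized by $p$-adic Grassmannians, which are compact. So it is enough to
treat one subtorus having an excess intersection everywhere. Its translates by
the $p$-adic monodromy group then have the same property. A translate by an
element congruent to $1$ modulo $p^m$ differs from the original subtorus by
$p^m$-th powers. We extract roots and let $m$ tend to infinity. The use of high
powers of Frobenius is borrowed from Chai's proof of his rigidity theorem
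\cite{Ch2}, and that theorem turns the limit into a strictly larger subtorus
with the same excess. Repeating this we reach the whole torus, which has no
excess.
\medskip

The paper is arranged as follows. In \S\ref{prelim} we recall the results on
monodromy groups that we use, and attach Serre--Tate coordinates to an ordinary
crystal. The transversality theorem is proved in \S\ref{transsec}, where
hypersurfaces do not appear. Two independent lemmas, one on Lie algebras and
one on the Kodaira--Spencer map, occupy \S\ref{lemmas}. In \S\ref{mainsec} we
prove the main theorem and give its applications.

\subsection*{Conventions and notations}
\subsubsection{}
We fix distinct primes $p$ and $\ell$. We put $k:=\overline{\mb{F}}_p$, and let
$K$ be the fraction field of its ring of Witt vectors. Points of $k$-schemes
are $k$-points unless stated otherwise. The completion of $M$ at $x$ is
$\widehat{M}_x=\mr{Spf}(\widehat{\mc{O}}_x)$, and $\mf{m}_x$ or $\mf{m}$ is the
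maximal ideal. The dimension of $\mr{Spf}(A)$ is the Krull dimension of $A$.

\subsubsection{}
Let $\Lambda$ be a free $\mb{Z}_p$-module of finite rank, and
$T:=\Lambda\otimes\widehat{\mb{G}}_m$ the associated formal torus over $k$. Its
subtori are the groups $T_S:=(S\cap\Lambda)\otimes\widehat{\mb{G}}_m$, where
$S$ is a $\mb{Q}_p$-subspace of $\Lambda\otimes\mb{Q}$.

\subsubsection{}
The Frobenius of an $F$-isocrystal is denoted by $\varphi$. For an
$F$-isocrystal $E$ over $k$, we write $E^i$ for its part of slope $i$, and put
$E^\flat:=\{v\in E\mid\varphi v=p^{-1}v\}$. This is a $\mb{Q}_p$-structure on
$E^{-1}$.

\section{Preliminaries}
\label{prelim}

\subsection{Review of monodromy groups}
\subsubsection{}
\label{compare}
Let $Z$ be a smooth geometrically connected variety over a finite field, with a
rational base point $x$. For a lisse $\mb{Q}_\ell$-sheaf $\ms{F}$, let
$G(\ms{F})$ be the Zariski closure of the image of the geometric fundamental
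group. For an overconvergent $F$-isocrystal $\mc{E}$, let $G(\mc{E})$ be the
Tannaka group of the underlying overconvergent isocrystal (cf.\ \cite{Cr}).

\begin{thm*}[{\cite[Theorem 1.2.1 and \S\S3--4]{DA1}}]
Assume that $\ms{F}$ and $\mc{E}$ are pure, and that at each closed point they
have the same characteristic polynomial of Frobenius, with rational
coefficients. Then $G(\ms{F})$ and $G(\mc{E})$ have semisimple neutral
components, the same dimension, and the same number of connected components.
\end{thm*}

The proof uses the Langlands correspondences of \cite{La} and \cite{Ab}, and
the theories of weights of \cite{De1} and \cite{AC}.

\subsubsection{}
\label{parabolic}
Assume that $\mc{E}$ has constant Newton polygon with integer slopes. As a
convergent $F$-isocrystal it has a slope filtration. Each graded piece is a
Tate twist of a unit-root $F$-isocrystal, so $\gr\mc{E}$ corresponds to a lisse
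$p$-adic sheaf.

\begin{thm*}[{\cite[Theorem 1.1.1]{DA2}, \cite[3.7]{Cr}}]
After extension of scalars to $K$, the Zariski closure of the geometric
monodromy of this sheaf is the image in $\mr{GL}(\gr\mc{E}_x)$ of the
stabilizer of the slope filtration in $G(\mc{E})$.
\end{thm*}

\subsection{Serre--Tate coordinates}
\begin{thm}[{\cite[Theorem 4.3]{Ch2}}]
\label{chai}
A reduced and irreducible closed formal subscheme of a formal torus over $k$
which is stable under an open subgroup of $\mb{Z}_p^\times$ is a subtorus.
\end{thm}

\begin{dfn}
\label{system}
Let $M$ be a smooth connected variety over $k$. A {\em Serre--Tate system} on
$M$ consists of a lisse sheaf $\Lambda$ of free $\mb{Z}_p$-modules and, for
each point $x$, an element $q_x\in\Lambda_x\otimes(1+\mf{m}_x)$, subject to the
following condition.
\begin{quote}
(K) For each $N$, there is an \'etale covering of $M$ by schemes $M'$ on which
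$\Lambda/p^N$ is constant, with elements
$u\in(\Lambda/p^N)\otimes\mc{O}(M')^\times$ such that $u=q_y$ in
$(\Lambda/p^N)\otimes\widehat{\mc{O}}_y^\times$ for all points $y$ of $M'$.
\end{quote}
We regard $q_x$ as a morphism
$\widehat{M}_x\to\Lambda_x\otimes\widehat{\mb{G}}_m$.
\end{dfn}

If all the $q_x$ come from a saturated lisse subsheaf $\Lambda'\subset\Lambda$,
then $(\Lambda',q)$ is again a Serre--Tate system. To see this, apply to $u$ aretraction $\Lambda/p^N\to\Lambda'/p^N$ over $M'$.

\subsubsection{}
\label{ordinary}
An ordinary $p$-divisible group $\mc{G}$ over $M$ defines a Serre--Tate system.
Here $\Lambda$ is the sheaf of homomorphisms from the Tate module of the
\'etale quotient to the cocharacter module of the multiplicative part, and
$q_x$ is the extension class of $\mc{G}$ over $\widehat{\mc{O}}_x$. Condition
(K) is Kummer theory applied to the extension class of $\mc{G}[p^N]$. The torus
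$\Lambda_x\otimes\widehat{\mb{G}}_m$ is the deformation space of $\mc{G}_x$,
and $q_x$ is the classifying morphism (cf.\ \cite{Ka3}).

Let $\mc{H}$ be a locally free $F$-crystal on $M$ which is {\em ordinary}: its
Newton and Hodge polygons are constant and equal. By \cite[2.4.2]{Ka2}, it has
a slope filtration by sub-$F$-crystals $\mc{H}_{\leq j}$ whose subquotients are
locally free and ordinary. In particular,
$\mc{H}_{\leq j+1}/\mc{H}_{\leq j-1}$, with Frobenius $p^{-j}\varphi$, is a
Dieudonn\'e crystal. The Dieudonn\'e functor is an equivalence over $M$ and
over $\mr{Spf}(k\dd{t})$ by \cite{dJ}. So this crystal comes from an ordinary
$p$-divisible group $\mc{G}_j$. We denote by $(\Lambda^{\mc{H}},q)$ the direct
sum of the Serre--Tate systems of the $\mc{G}_j$. We have
\begin{equation*}
 \Lambda^{\mc{H}}_x\otimes\mb{Q}
 =\bigoplus_j\Hom(\gr_{j+1}\mc{H}_x,\gr_j\mc{H}_x)^\flat
 =\End(\mc{H}_x)^\flat,
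\end{equation*}
where, here and below, $\Hom$ and $\End$ are formed after inverting $p$. The
$q_x$ are the reductions of Deligne's canonical coordinates \cite{De2}.

\subsubsection{}
\label{subtorus}
Fix an integer $n$. Let $\mu$ be the endomorphism of $\gr\mc{H}$ which is
multiplication by $j-n/2$ on $\gr_j\mc{H}$. It is a horizontal
$\varphi$-invariant section of $\gr_0\End(\mc{H})$.

\begin{lem*}
Let $\gamma\colon\mr{Spf}(k\dd{t})\to\widehat{M}_x$ be an arc, and let
$\mf{a}\subset\gamma^*\End(\mc{H})$ be a sub-$F$-isocrystal with
$\mu\in\gr_0\mf{a}$. Then $q_x\circ\gamma$ factors through $T_S$, where
$S:=\mf{a}_x^\flat$.
\end{lem*}
\begin{proof}
Put $\mf{e}:=\gamma^*\End(\mc{H})$. The graded pieces of its slope filtration
are constant. Pull back the sequence
\begin{equation*}
 0\to\gr_{-1}\mf{e}\to\mf{e}_{\leq0}/\mf{e}_{\leq-2}\to\gr_0\mf{e}\to0
\end{equation*}
by $\mu$. We get a class $\xi$ in
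$\mr{Ext}^1(K,\gr_{-1}\mf{e})=\mf{e}_x^\flat\otimes_{\mb{Q}_p}
\mr{Ext}^1(K,K(1))$, where extensions are taken among $F$-isocrystals over
$k\dd{t}$. Let $\xi_j$ be the extension class of
$\gamma^*(\mc{H}_{\leq j+1}/\mc{H}_{\leq j-1})$. Up to a sign independent of
$j$, the connecting homomorphism sends the identity of $\gr_j\mc{H}$ to
$\xi_{j-1}-\xi_j$. Hence $\xi=\pm\sum_j\xi_j$. In other words, $\pm\xi$ is the
image of $q_x\circ\gamma$ under the map induced by the $\mb{Z}_p$-linear map
\begin{equation*}
 1+tk\dd{t}=\mr{Ext}^1(\mb{Q}_p/\mb{Z}_p,\mu_{p^\infty})\to
 \mr{Ext}^1(K,K(1)).
\end{equation*}
This last map is injective, since its source is torsion free and the
Dieudonn\'e functor is fully faithful. The slope filtration is exact and
$\mu\in\gr_0\mf{a}$, so $\xi$ comes from $\gr_{-1}\mf{a}$. Thus every linear
form on $\Lambda^{\mc{H}}_x$ vanishing on $S$ kills $q_x\circ\gamma$.
\end{proof}

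\section{Transversality to formal subtori}
\label{transsec}
Throughout this section, $(\Lambda,q)$ is a Serre--Tate system on a smooth
connected variety $M$ over $k$.

\subsection{Inverse images of subtori}
\subsubsection{}
\label{setup}
Let $M_N$ be the connected Galois covering of $M$ cut out by $\Lambda/p^N$, and
put $\widetilde{M}:=\varprojlim M_N$. On $\widetilde{M}$ the sheaf $\Lambda$ is
constant. We denote its value by $\Lambda$ again, and put
$W:=\Lambda\otimes\mb{Q}$ and $T:=\Lambda\otimes\widehat{\mb{G}}_m$. The Galois
group $\Gamma$ of $\widetilde{M}/M$ is a closed subgroup of
$\mr{GL}(\Lambda)$.

A point $x$ of $\widetilde{M}$ gives a morphism $q_x\colon\widehat{M}_x\to T$,
where the completion is taken at the image of $x$ in $M$. For a subspace
$S\subset W$, put
\begin{equation*}
 w(x,S):=\dim q_x^{-1}(T_S),\qquad w(S):=\min_x w(x,S).
\end{equation*}
As $x$ runs through a fiber of $\widetilde{M}\to M$, the morphism $q_x$ runs
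through a $\Gamma$-orbit. Therefore
\begin{equation}
 \label{translates}
 w(x,gS)\geq w(S)\qquad\text{for all $x$ and all $g\in\Gamma$.}
\end{equation}

Given $S$ and $x$, we denote by $\pi\colon T\to T':=T/T_S$ the projection, and
put $\psi:=\pi\circ q_x$. Fix a basis $(a_i)$ of the annihilator of $S$ in
$\Lambda^\vee$. Then $\psi$ has coordinates $\psi_i:=a_i(q_x)\in1+\mf{m}_x$,
and $q_x^{-1}(T_S)$ is defined by the $\psi_i-1$. With $u$ as in (K), let $u_i$
be a unit representing $a_i(u)$. Then $\psi_i/u_i$ is a $p^N$-th power, so
\begin{equation}
 \label{approx}
 \psi_i\equiv u_i/u_i(x)\pmod{\mf{m}_x^{p^N}}.
\end{equation}

We shall use the following consequence of Nakayama's lemma. If an ideal
$I\subset\widehat{\mc{O}}_x$ satisfies
$\dim_k\widehat{\mc{O}}_x/(I+\mf{m}^{r+1})\leq r$, then $\mf{m}^r\subset I$.

\begin{lem}
\label{semicont}
Let $S\subset W$ be a subspace. There are a dense open subset $M'\subset M$ and
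a $p$-adic neighborhood $\mc{N}$ of $S$ in its Grassmannian such that
$w(y,S')\leq w(S)$ for all $S'\in\mc{N}$ and all points $y$ of $\widetilde{M}$
above $M'$.
\end{lem}
\begin{proof}
Put $w:=w(S)$, and take $x$ with $w(x,S)=w$. Choose regular functions
$f_1,\dots,f_w$ near $x$, vanishing at $x$, such that the ideal $(f,\psi-1)$
has finite colength $r$. Take $N$ with $p^N>r$, and an \'etale neighborhood of
$x$ over $M_N$ on which the $f_j$ and $u_i$ are defined. On this neighborhood
the function
\begin{equation*}
 y\mapsto\dim_k\mc{O}_y/\bigl(f-f(y),\,u-u(y),\,\mf{m}_y^{r+1}\bigr)
\end{equation*}
is the fiber dimension of a coherent sheaf, namely a quotient of a sheaf of
principal parts. Its value at $x$ is $r$ by (\ref{approx}), so it is at most
$r$ near $x$. By (\ref{approx}) again, $w(y,S)\leq w$ for all $y$ above some
non-empty open subset of $M_N$.

The functions $u_i$ depend only on the $a_i$ modulo $p^N$. So the same bound
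holds, above the same open subset, for every $S'$ whose annihilator has a basis
congruent to $(a_i)$ modulo $p^N$. Since $M_N$ is irreducible and finite over
$M$, that open subset contains the inverse image of a dense open subset of $M$.
\end{proof}

\subsubsection{}
\label{product}
Let $x$ be a point with $w(x,S)=w(S)=:w$. Put $A:=\widehat{\mc{O}}_x$, and
choose $f_1,\dots,f_w\in\mf{m}$ such that $(f,\psi-1)$ has finite colength $r$.
Let $Y\subset T'$ be the closed formal subscheme defined by the kernel of
$\psi^*\colon\mc{O}(T')\to A$.

\begin{lem*}
The morphism $(f,\psi)\colon\widehat{M}_x\to\widehat{\mb{A}}^w\times Y$ is
finite, and is injective on rings of functions. In particular,
$\dim\psi^{-1}(Y')=w+\dim Y'$ for every non-empty closed formal subscheme
$Y'\subset Y$.
\end{lem*}
\begin{proof}
Only the injectivity needs a proof. Choose coordinates $A=k\dd{z}$, and let
$\epsilon$ be a second set of variables. Let $J\subset A\dd{\epsilon}$ be the
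ideal generated by the $\psi_i(z+\epsilon)-\psi_i(z)$. Put $E:=\mr{Frac}(A)$
and $B:=E\dd{\epsilon}/JE\dd{\epsilon}$.

We claim that $\dim B\geq w$. Given $s\geq1$, take $N$ with $p^N\geq s$. Since
$\psi_i/u_i$ is a $p^N$-th power, $J$ is generated modulo $(\epsilon)^s$ by the
$u_i(z+\epsilon)-u_i(z)$. Thus $A\dd{\epsilon}/(J+(\epsilon)^s)$ is the
completion at $x$ of a coherent sheaf on an \'etale neighborhood of $x$ over
$M_N$. By (\ref{approx}), the fiber of this sheaf at a point $y$ is the ring of
$q_y^{-1}(T_S)$ modulo $\mf{m}_y^s$. As $w(y,S)\geq w$, this fiber has dimension
at least $\binom{s-1+w}{w}$. This holds for every $y$, so the generic rank
$\dim_EB/(\epsilon)^s$ obeys the same bound. The claim follows.

Put $\eta_j:=f_j(z+\epsilon)-f_j(z)$. The finite $A$-module
$A\dd{\epsilon}/(J,\eta,(\epsilon)^{r+1})$ has special fiber of dimension $r$,
so its generic fiber has dimension at most $r$. Hence $B/(\eta)$ is artinian,
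and the homomorphism $E\dd{X_1,\dots,X_w}\to B$ sending $X_j$ to $\eta_j$ is
finite. By the claim, it is injective.

Now let $h=\sum_\alpha h_\alpha X^\alpha\in\mc{O}(T')\dd{X}$ satisfy
$h(f,\psi)=0$. Replacing $z$ by $z+\epsilon$, we find $h(f+\eta,\psi)=0$ in
$B$. By the injectivity just shown, $h(f+X,\psi)=0$ in $A\dd{X}$. Substituting
$X-f$ for $X$ gives $\psi^*h_\alpha=0$ for all $\alpha$, as required.
\end{proof}

\subsection{The transversality theorem}
\subsubsection{}
\label{trans}
A subspace of $W$ is called {\em quasi-stable} if it is stable under an open
subgroup of $\Gamma$.

\begin{thm*}
Assume that $W$ has only finitely many quasi-stable subspaces. Let $w_0\geq0$
be an integer such that $w(W')\leq w_0$ for every quasi-stable $W'\neq W$. Then
there is a dense open subset $M^\circ\subset M$ such that
\begin{equation*}
 w(x,S)\leq\max\{w_0,\ \dim M-\codim S\}
\end{equation*}
for every subspace $S\subset W$ and every point $x$ above $M^\circ$.
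\end{thm*}

The proof is given in \ref{prooftrans}, after the following key step.

\subsubsection{}
\label{key}
We keep the notation of \ref{product} and the finiteness assumption of the
theorem.

\begin{prop*}
Assume that $S\neq W$, and that $w(x,W')<w$ for every quasi-stable $W'\neq W$.
Then $Y$ contains a non-trivial subtorus of $T'$.
\end{prop*}
\begin{proof}
Let $\mc{R}$ be the valuation ring of a completed algebraic closure of
$k(\!(t)\!)$, with valuation $v$ normalized by $v(t)=1$. The group $\mb{U}$ of
principal units of $\mc{R}$ is a $\mb{Q}_p$-vector space. We write it
additively, so that $T(\mc{R})=W\otimes\mb{U}$ and
$T_S(\mc{R})=S\otimes\mb{U}$. For an $\mc{R}$-point $y$ of a formal torus, let
$v(y)$ be the minimum of $v(\chi(y)-1)$ over the characters $\chi$. Then
\begin{equation*}
 v(y+y')\geq\min\{v(y),v(y')\},\qquad v(py)=p\,v(y),
\end{equation*}
and homomorphisms of formal tori do not decrease $v$. For $\mc{R}$-points
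$\zeta$, $\gamma$ of $\widehat{M}_x$, we denote by $v(\zeta)$ and
$v(\zeta-\gamma)$ the minimum of the valuations of the coordinates.

\medskip\noindent
{\bf Step 1: Choice of points and of a monodromy element.}
Put $\Sigma:=q_x^{-1}(T_S)$. It has dimension $w\geq1$, and $f$ makes it finite
over $\widehat{\mb{A}}^w$. For each quasi-stable $W'\neq W$, the image of
$\Sigma\cap q_x^{-1}(T_{W'})$ is a proper closed formal subscheme of
$\widehat{\mb{A}}^w$. Choose $\tau\in(tk\dd{t})^w$ outside these finitely many
images. Let $\gamma_1,\dots,\gamma_s$ be the points of $\Sigma(\mc{R})$ above
$\tau$.

For each $i$, the closed subset $\{g\in\Gamma\mid\pi g\,q_x(\gamma_i)=0\}$ has
empty interior. Indeed, suppose that it contains $g_1\Gamma'$ for an open
subgroup $\Gamma'$. Then $q_x(\gamma_i)$ lies in $T_{W'}(\mc{R})$ for the
quasi-stable subspace $W':=\bigcap_{g\in\Gamma'}(g_1g)^{-1}S$, contrary to the
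choice of $\tau$.

We may therefore choose $g_0\in\Gamma$, congruent to $1$ modulo $p^2$, with
$\pi g_0\,q_x(\gamma_i)\neq0$ for all $i$. Put $L:=\log g_0$, so that $L^j/j!$
preserves $\Lambda$ for all $j$. Let $j_i$ be the least integer for which
\begin{equation*}
 y_i:=\pi\,\frac{L^{j_i}}{j_i!}\,q_x(\gamma_i)
\end{equation*}
is non-zero. Since $\psi(\gamma_i)=0$, we have $j_i\geq1$.

\medskip\noindent
{\bf Step 2: A \L ojasiewicz inequality.}
Since $\mf{m}^r\subset(f,\psi-1)$, we have $v(\gamma_i)\geq1/r$. We claim that
there is a constant $C>0$ such that
\begin{equation}
 \label{loja}
 v(\psi(\zeta))\leq C\max_i v(\zeta-\gamma_i)
\end{equation}
for all $\zeta\in\widehat{M}_x(\mc{R})$ with $f(\zeta)=\tau$ and
$v(\zeta)\geq1/r$.

Let $\mc{R}'$ be the ring of integers of a finite extension of $k(\!(t)\!)$
over which the $\gamma_i$ are defined. The ring
$\mc{R}'\dd{z}/(f-\tau,\psi-1)$ is finite over $\mc{R}'$, and its generic fiber
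is supported at the $\gamma_i$. Hence, for some $c$, the ideal
$(f-\tau,\psi-1)$ contains the ideal $t^c\prod_i(z-\gamma_i)^c$. Evaluating at
$\zeta$ gives $v(\psi(\zeta))\leq c+c\sum_iv(\zeta-\gamma_i)$. Each
$v(\zeta-\gamma_i)$ is at least $1/r$, so we may take $C=c(r+s)$.

\medskip\noindent
{\bf Step 3: Translating the subtorus.}
Let $\alpha\in\mb{Z}_p^\times$, and let $m$ be an integer with
$p^m>\max\{r,C\}$. The element $g:=\exp(p^m\alpha L)$ lies in $\Gamma$, and is
congruent to $1$ modulo $p^m$. The coordinates of $\pi g\,q_x$ are thus
congruent to the $\psi_i$ modulo $\mf{m}^{r+1}$. So the $f_j$, together with
the equations of $\Sigma_g:=q_x^{-1}(T_{g^{-1}S})$, generate an ideal containing
$\mf{m}^r$. In particular, $\Sigma_g$ is finite over $\widehat{\mb{A}}^w$. By
(\ref{translates}) it has dimension at least $w$, so it surjects onto
$\widehat{\mb{A}}^w$. Choose $\zeta\in\Sigma_g(\mc{R})$ above $\tau$. Then
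$v(\zeta)\geq1/r$.

Let $i$ realize the maximum in (\ref{loja}). The equation
$\pi g\,q_x(\zeta)=0$ can be written as
\begin{equation}
 \label{three}
 \psi(\zeta)+b+\delta=0,
\end{equation}
where
\begin{equation*}
 b:=\pi(g-1)\,q_x(\gamma_i),\qquad
 \delta:=\pi(g-1)\bigl(q_x(\zeta)-q_x(\gamma_i)\bigr).
\end{equation*}
By (\ref{loja}), we have
$v(\delta)\geq p^m\,v(\zeta-\gamma_i)\geq(p^m/C)\,v(\psi(\zeta))$. As $p^m>C$,
equation (\ref{three}) forces $v(\psi(\zeta))=v(b)$. Therefore
\begin{equation}
 \label{error}
 v(\delta)\geq(p^m/C)\,v(b).
\end{equation}

\medskip\noindent
{\bf Step 4: Passage to the limit.}
Keep $\alpha$ fixed and let $m$ run through the factorials. Passing to a
subsequence, we may assume that $i$ is constant. Write $j:=j_i$ and $y:=y_i$.
The exponential series gives
\begin{equation*}
 v(p^{-mj}b-\alpha^jy)\geq p^m\,v(q_x(\gamma_i)).
\end{equation*}
Hence $p^{-mj}b$ tends to $\alpha^jy\neq0$. By (\ref{error}), $p^{-mj}\delta$
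tends to $0$. By (\ref{three}), $p^{-mj}\psi(\zeta)$ tends to $-\alpha^jy$.

Write $\mc{O}(T')$ as a power series ring in the variables $\chi-1$, where
$\chi$ runs through a basis of characters. Multiplication by $p$ raises these
variables to the $p$-th power. Let $h$ be in the ideal of $Y$, and let $h_m$ be
obtained from $h$ by extracting $p^{mj}$-th roots of its coefficients. Since
$h(\psi(\zeta))=0$, we get
\begin{equation*}
 h_m\bigl(p^{-mj}\psi(\zeta)\bigr)=0.
\end{equation*}
Each coefficient of $h$ lies in a finite field, and $m$ is a factorial. So
$h_m$ agrees with $h$ up to an order which tends to infinity. In the limit,
$h(-\alpha^jy)=0$.

\medskip\noindent
{\bf Step 5: Conclusion.}
We have shown that $\mb{Z}_p^\times$ is covered by the finitely many closed
subsets $\{\alpha\mid-\alpha^{j_i}y_i\in Y(\mc{R})\}$. One of them has an
interior point, and $\alpha\mapsto\alpha^{j_i}$ is an open map. Hence there are
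a non-zero $y\in T'(\mc{R})$ and an open subgroup
$\Delta\subset\mb{Z}_p^\times$ with $\Delta y\subset Y(\mc{R})$. The closed
formal subscheme $\bigcap_{\alpha\in\Delta}\alpha^{-1}Y$ of $Y$ is stable under
$\Delta$. It contains $y$, so it has an irreducible component of positive
dimension. With its reduced structure, this component is stable under a
subgroup of finite index in $\Delta$, which is open. It is a subtorus by
Theorem \ref{chai}.
\end{proof}

\subsubsection{Proof of Theorem \ref{trans}}
\label{prooftrans}
\mbox{}\\
We use descending induction on $\dim S$. There is nothing to prove for $S=W$.
Let $s<\dim W$, and assume that the inequality holds above a dense open subset
$M^1$ for all subspaces of dimension greater than $s$. By Lemma \ref{semicont},
we may shrink $M^1$ so that $w(x,W')\leq w_0$ above it for all quasi-stable
$W'\neq W$.

Let $S$ have dimension $s$, and suppose that
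$w:=w(S)>\max\{w_0,\dim M-\codim S\}$. By Lemma \ref{semicont}, there is $x$
above $M^1$ with $w(x,S)=w$. By Proposition \ref{key}, $Y$ contains
$T_{S'}/T_S$ for some $S'\supsetneq S$. By Lemma \ref{product},
\begin{equation*}
 w(x,S')=w+\dim(S'/S)>\max\{w_0,\ \dim M-\codim S'\}.
\end{equation*}
This contradicts the choice of $M^1$. Thus
$w(S)\leq\max\{w_0,\dim M-\codim S\}$ for all $S$ of dimension $s$. The
Grassmannian of such subspaces is compact, so finitely many of the
neighborhoods in Lemma \ref{semicont} cover it. Intersecting the corresponding
open subsets of $M$ completes the induction.
\qed

\section{Graded Lie algebras and the Kodaira--Spencer map}
\label{lemmas}

\subsection{Graded subalgebras}
\subsubsection{}
\label{graded}
Let $V=V_0\oplus\dots\oplus V_\nu$ be a finite dimensional vector space over a
field of characteristic zero, with $\nu\geq3$ and all $V_i\neq0$. Suppose that
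$V$ has a non-degenerate $(-1)^\nu$-symmetric form for which $V_i$ is
orthogonal to $V_j$ unless $i+j=\nu$. We put
\begin{equation*}
 h:=\min_{1\leq i\leq\nu-1}\dim V_i,\qquad m:=\lfloor\nu/2\rfloor,
\end{equation*}
and assume that $h\geq3$.

Let $\mf{g}$ be the Lie algebra of the isometry group. It contains the element
$\mu$ acting by $i-\nu/2$ on $V_i$, and is graded by the eigenspaces $\mf{g}^i$
of $\mr{ad}\,\mu$. For a Borel subalgebra for which $\mu$ is dominant, the
simple roots have degree $0$ or $1$. So $\mf{g}^{-1}$, $\mf{g}^0$ and
$\mf{g}^1$ generate $\mf{g}$. We have
\begin{equation}
 \label{pieces}
 \mf{g}^{-1}=\bigoplus_{0\leq j<\nu/2}W_j.
\end{equation}
Here $W_j=\Hom(V_{j+1},V_j)$ for $j<m$. When $\nu$ is odd, $W_m$ is the
subspace $\mr{Sym}^2V_m$ of $\Hom(V_{m+1},V_m)$. The $W_j$ are absolutely
irreducible $\mf{g}^0$-modules of dimension at least $h$. They are pairwise
non-isomorphic, since the center of $\mf{g}^0$ acts on them by different
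characters.

\begin{lem}
\label{lie}
Let $\mf{h}\subset\mf{g}$ be a semisimple graded subalgebra, possibly zero. If
$\dim(\mf{g}^{-1}/\mf{h}^{-1})<h$, then $\mf{h}=\mf{g}$.
\end{lem}
\begin{proof}
We may work over $\mb{C}$. The connected group with Lie algebra
$\mf{h}+\mb{C}\mu$ is reductive. Choose a maximal compact subgroup of it
containing the circle $\exp(\sqrt{-1}\,\mb{R}\mu)$. Enlarge it to a maximal
compact subgroup of the isometry group, and give $V$ an invariant hermitian
metric. Then taking adjoints preserves $\mf{g}$ and $\mf{h}$, and fixes $\mu$.
The orthogonal complement $\mf{n}$ of $\mf{h}$ in $\mf{g}$ is graded, is stable
under adjoints, and satisfies $[\mf{n},\mf{h}]\subset\mf{n}$.

It is enough to show that $\mf{n}^0=0$. Indeed, $\mf{h}^{-1}$ is then a
$\mf{g}^0$-submodule of codimension less than $h$, so it equals $\mf{g}^{-1}$.
By taking adjoints, $\mf{h}$ contains $\mf{g}^1$ as well.

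The space $\mf{n}^0$ is spanned by self-adjoint elements; let $z$ be one. The
operator $\mr{ad}\,z$ on $\mf{g}^{-1}$ is self-adjoint. It maps $\mf{h}^{-1}$
into $\mf{n}^{-1}$, so the associated hermitian form vanishes on
$\mf{h}^{-1}$. Counting multiplicities, we obtain:
\begin{quote}
$(*)$ On $\mf{g}^{-1}$, the operator $\mr{ad}\,z$ has fewer than $h$ positive
eigenvalues, and fewer than $h$ negative eigenvalues.
\end{quote}

We first show that $z=0$ on $V_m$. Suppose otherwise. If $\nu$ is even, the
spectrum of $z$ on $V_m$ is symmetric about $0$ and $\dim V_m\geq3$. So every
real number differs from at least two of the eigenvalues on $V_m$. Hence
$\mr{ad}\,z$ has at least $2\dim V_{m-1}\geq2h$ non-zero eigenvalues on
$W_{m-1}$, contrary to $(*)$.

If $\nu$ is odd, let $\alpha>0$ be the largest absolute value of an eigenvalue
on $V_m$. Let $s$ and $t$ be the multiplicities of $\alpha$ and $-\alpha$.
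Changing the sign of $z$, we may assume that $s\geq t$. The number of positive
eigenvalues on $\mr{Sym}^2V_m$ is at least
\begin{equation*}
 \frac{s(s+1)}{2}+(\dim V_m-s-t)\ \geq\ h+\frac{(s-1)(s-2)}{2}+(s-t-1).
\end{equation*}
This contradicts $(*)$ if $s>t$. If $s=t$, there are at least $h-1$ eigenvalues
of each sign on $W_m$. In that case $z$ is not scalar on $V_m$, so there is a
further non-zero eigenvalue on $W_{m-1}$. This again contradicts $(*)$.

Finally, suppose that $z=0$ on $V_{j+1}$, where $0\leq j<m$. A non-zero
eigenvalue of $z$ on $V_j$ would occur on $W_j$ with multiplicity at least
$\dim V_{j+1}\geq h$. So $z=0$ on $V_j$. Thus $z$ vanishes on $V_0,\dots,V_m$,
and hence on $V$.
\end{proof}

\subsection{Infinitesimal Torelli theorem}
\subsubsection{}
\label{numerics}
Fix positive integers $n$ and $d$. For the rest of the paper we assume that
\begin{equation}
 \label{hyp}
 \nu:=n-2\Bigl\lfloor\frac{n+1}{d}\Bigr\rfloor\geq3,
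 \qquad\text{and that}\qquad p\nmid d\ \text{ or }\ d\nmid n+2.
\end{equation}
In particular $n,d\geq3$. Let $R_a$ be the space of forms of degree $a$ in
$n+2$ variables over $k$. We put
\begin{gather*}
 a_i:=(i+1)d-n-2,\qquad i_0:=\lfloor(n+1)/d\rfloor,\\
 \sigma:=(n+2)(d-2),\qquad e:=\dim R_d-(n+2)^2.
\end{gather*}
Then $a_i+a_{n-i}=\sigma$, and $a_i\geq0$ if and only if $i\geq i_0$.

The primitive Hodge number $h^{n-i,i}$ of a smooth hypersurface of dimension
$n$ and degree $d$ is the coefficient of $t^{a_i}$ in
$(1+t+\dots+t^{d-2})^{n+2}$ (cf.\ \cite{Gr}, and \cite[XI]{SGA7} for the
independence of the characteristic). This polynomial has degree $\sigma$. It is
symmetric and unimodal, and its coefficient of $t^d$ is $e$. So the primitive
Hodge numbers are non-zero exactly for $i_0\leq i\leq n-i_0$, and
\begin{equation}
 \label{hodge}
 h^{n-i,i}_{\mr{prim}}\geq e\geq3\qquad\text{for }i_0<i<n-i_0.
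\end{equation}

\subsubsection{}
\label{torelli}
The next lemma is due to Griffiths \cite{Gr} in characteristic zero. We give
the usual Koszul argument, with the change needed when $p$ divides $d$.

\begin{lem*}
Let $F\in R_d$ define a smooth hypersurface $X$, and let
$i_0\leq i<n-i_0$. Cup product with the Kodaira--Spencer class defines a map
\begin{equation*}
 R_d\to\Hom\bigl(H^i(X,\Omega^{n-i}),H^{i+1}(X,\Omega^{n-i-1})\bigr).
\end{equation*}
Its kernel has dimension at most $(n+2)^2$.
\end{lem*}
\begin{proof}
On $P:=\mb{P}^{n+1}$, let $\mc{D}$ be the sheaf of differential operators of
order at most one on $\mc{O}(d)$. It is an extension of the tangent sheaf
$\mc{T}_P$ by $\mc{O}$, and is isomorphic to $\mc{O}(1)^{n+2}$ if $p\nmid d$.
Applying operators to $F$ gives an exact sequence
\begin{equation*}
 0\to\mc{T}\to\mc{D}\to\mc{O}(d)\to0,\qquad\mc{T}:=\mc{T}_P(-\log X).
\end{equation*}
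Let $\kappa\in H^1(\mc{T}(-d))$ be its class. For $G\in R_d$, the class
$\kappa G\in H^1(\mc{T})$ restricts, up to sign, to the Kodaira--Spencer class
of $G$. The kernel of $G\mapsto\kappa G$ has dimension at most
$h^0(\mc{D})=(n+2)^2$. So it suffices to show that $G$ has non-zero image
whenever $\kappa G\neq0$.

Up to sign, multiplication by $\kappa$ is the connecting map of the sequences
\begin{equation*}
 0\to\textstyle\bigwedge^j\mc{T}\to\bigwedge^j\mc{D}\to
 \bigl(\bigwedge^{j-1}\mc{T}\bigr)(d)\to0.
\end{equation*}
For $1\leq j\leq n$, we have $H^j((\bigwedge^j\mc{D})(t))=0$ if $p\nmid d$. By
Bott's formula, this also holds whenever $t\neq-n-2$. We apply this to
$t=(n-j+1)d-2n-4$, which is allowed by (\ref{hyp}). It follows that
\begin{equation*}
 \kappa^n\colon R_{\sigma-d}\to
 H^n\bigl((\textstyle\bigwedge^n\mc{T})(d-2n-4)\bigr)
\end{equation*}
is surjective. The target is Serre dual to $H^1(\mc{T})$. Hence the linear form
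\begin{equation*}
 \lambda\colon R_{\sigma-d}\to H^{n+1}(\mc{O}(-n-2)),\qquad
 Q\mapsto\kappa^{n+1}GQ,
\end{equation*}
is non-zero.

We have $a_i+a_{n-1-i}=\sigma-d$, and both summands are non-negative. So the
pairing $(Q,Q')\mapsto\lambda(QQ')$ on $R_{a_i}\times R_{a_{n-1-i}}$ has rank
$\rho\geq1$. It factors through $Q\mapsto\kappa G\cdot\kappa^iQ$. Since
$(\bigwedge^i\mc{T})(d-n-2)=\Omega_P^{n+1-i}(\log X)$, the map
\begin{equation}
 \label{logmap}
 \kappa G\colon H^i\bigl(\Omega_P^{n+1-i}(\log X)\bigr)\to
 H^{i+1}\bigl(\Omega_P^{n-i}(\log X)\bigr)
\end{equation}
has rank at least $\rho$. Up to sign, the residue map intertwines
(\ref{logmap}) with the map in the lemma. On the target of (\ref{logmap}), the
kernel of the residue is the image of $H^{i+1}(P,\Omega^{n-i})$. This has
dimension at most one. It vanishes if $p\nmid d$, because the Gysin map is then
surjective. This finishes the proof when $p\nmid d$.

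It remains to show that $\rho\geq2$ when $d\nmid n+2$. In this case
$0<a_i<\sigma-d$. Let $\overline{R}$ be the graded Gorenstein quotient of
$\bigoplus R_a$ defined by $\lambda$, so that $\rho=\dim\overline{R}_{a_i}$.
Suppose that $\rho=1$. If $a>0$ and $\overline{R}_a$ is spanned by a monomial
divisible by a variable $x_0$, then $\overline{R}_{a+1}=x_0\overline{R}_a$.
By induction $\overline{R}_{\sigma-d-1}$ is a line, and by duality so is
$\overline{R}_1$. Hence $\lambda$ is proportional to evaluation at a point of
$P$. But $\lambda$ kills all multiples of $F$ and of its partial derivatives,
since these lie in the image of $H^0(\mc{D}(\sigma-2d))$. As $\sigma-d\geq d$,
this point would be a singular point of $X$, which is a contradiction.
\end{proof}

\section{Non-density of special subvarieties}
\label{mainsec}

\subsection{The main theorem}
\subsubsection{}
Let $U$ be the scheme over $\mb{F}_p$ of forms of degree $d$ in $n+2$ variables
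which define smooth hypersurfaces. The group $\mr{GL}_{n+2}$ acts on $U$ with
finite stabilizers by \cite{MM}. All orbits thus have the same dimension, and
are closed. A morphism $Z\to U_k$ from a connected $k$-variety is called
{\em isotrivial} if its image lies in one orbit. We denote by $\ms{P}_\ell$ the
lisse $\mb{Q}_\ell$-sheaf on $U$ given by the primitive cohomology in degree
$n$.

\begin{thm}
\label{main}
Assume that $n-2\lfloor(n+1)/d\rfloor\geq3$, and that $p\nmid d$ or
$d\nmid n+2$. Then there is a dense open subscheme $U^\circ\subset U$,
independent of $\ell$, with the following property. Let $Z$ be a smooth
connected variety over $k$, and let $Z\to U_k$ be a non-isotrivial morphism
whose image meets $U^\circ$. Then the neutral component of
$G(\ms{P}_\ell|_Z)$ is the full symplectic group if $n$ is odd, and the full
special orthogonal group if $n$ is even.
\end{thm}

\begin{rem*}
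The morphism $Z\to U_k$ may be inseparable. No bound is imposed on its degree
or on its ramification at infinity.
\end{rem*}

\subsection{Proof of the theorem}
\subsubsection{}
Let $\mc{H}$ be the $n$-th relative crystalline cohomology of the universal
hypersurface. It is a locally free $F$-crystal. The family lifts to
characteristic zero, so its primitive part defines an overconvergent
$F$-isocrystal $\mc{P}$ by \cite[Th\'eor\`eme 5]{Be}. The pair
$(\ms{P}_\ell,\mc{P})$ satisfies the assumptions of Theorem \ref{compare} by
\cite{KM}, and so do its pull-backs.

Let $M\subset U_k$ be the ordinary locus. It is open, and is dense by a theorem
of Illusie \cite{Il}. We apply \ref{ordinary} to $\mc{H}|_M$. Let
$\mf{g}\subset\End(\mc{P})\subset\End(\mc{H})$ be the sub-$F$-isocrystal of
infinitesimal isometries of $\mc{P}$. At a point $x$ of $M$, the slope
decomposition $V_i:=\mc{P}_x^{i_0+i}$ puts us in the situation of
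\ref{graded}. By (\ref{hodge}), we have $h\geq e$.

The section $\mu$ of \ref{subtorus} lies in $\gr_0\mf{g}$. By Lemma
\ref{subtorus}, applied to all arcs, $q_x$ factors through the subtorus
attached to $\mf{g}_x^\flat$. We thus obtain a Serre--Tate system $(\Lambda,q)$
on $M$ with $\Lambda_x:=\Lambda^{\mc{H}}_x\cap\mf{g}_x^\flat$.

\begin{lem}
\label{verify}
This system satisfies the assumptions of Theorem \ref{trans} with
$w_0=(n+2)^2$.
\end{lem}
\begin{proof}
The group $G(\ms{P}_\ell|_M)$ is the full symplectic or orthogonal group by
Deligne's theorem (cf.\ \cite[4.4.1]{De1}, \cite[11.4.9]{KS}). By Theorem
\ref{compare}, $G(\mc{P}|_M)$ has Lie algebra $\mf{g}_x$. By Theorem
\ref{parabolic}, the Zariski closure of the geometric monodromy of $\gr\mc{P}$
has Lie algebra $\mf{g}_x^0$. Hence, for a quasi-stable subspace $W'$, the
space $W'\otimes K$ is a $\mf{g}_x^0$-submodule of $\mf{g}_x^{-1}$. It is
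therefore a sum of some of the pieces in (\ref{pieces}). In particular, there
are finitely many quasi-stable subspaces.

If $W'\neq W$, one of the pieces is missing. So, for some $j$ with
$i_0\leq j<n-i_0$, the $p$-divisible group $\mc{G}_j$ is constant over
$q_x^{-1}(T_{W'})$. Then the Kodaira--Spencer map of $\mc{G}_j$ vanishes on the
tangent space of this formal scheme.

Let us identify that map. At each point of $M$, the crystal is the direct sum
of its isoclinic parts. By Mazur's theorem \cite{Ma}, $\mr{Fil}^j$ on
$\mc{H}/p$ is the sum of the reductions of the parts of slope at least $j$. So
the Hodge filtration is opposite to the slope filtration modulo $p$, and it
induces the Hodge filtration of the Dieudonn\'e crystal
$\mc{H}_{\leq j+1}/\mc{H}_{\leq j-1}$. Hence the Kodaira--Spencer map of
$\mc{G}_j$ is the map $\gr_{\mr{Fil}}^{j+1}\to\gr_{\mr{Fil}}^j$ induced by the
Gauss--Manin connection. By \cite[1.4.1.7]{Ka1}, this is cup product with the
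Kodaira--Spencer class. Lemma \ref{torelli}, with $i=n-j-1$, now shows that the
tangent space of $q_x^{-1}(T_{W'})$ has dimension at most $(n+2)^2$.
\end{proof}

\subsubsection{}
Let $M^\circ$ be the open subset given by Theorem \ref{trans}. We define
$U^\circ$ to be the intersection of its finitely many conjugates over
$\mb{F}_p$. Since $\dim M=(n+2)^2+e$, we have the following property:
\begin{equation}
 \label{property}
 \begin{split}
 &\text{if $x\in U^\circ(k)$ and $S\subset\mf{g}_x^\flat$ satisfy
 $\dim q_x^{-1}(T_S)>(n+2)^2$,}\\
 &\text{then $\codim S<e$.}
 \end{split}
\end{equation}

\subsubsection{Conclusion of the proof}
\mbox{}\\
Let $Z\to U_k$ be as in the theorem. Any two points of $Z$ lie on an
irreducible curve, and restriction to a curve can only decrease the monodromy.
So we may assume that $Z$ is a smooth curve mapping into $U^\circ$. After
passing to a finite \'etale covering, we may assume that $G(\ms{P}_\ell|_Z)$ is
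connected. Choose a point $z$ of $Z$, with image $x$, and a finite field over
which $Z\to U$ and $z$ are defined. By Theorem \ref{compare}, the group
$H:=G(\mc{P}|_Z)$ is connected and semisimple. By the same theorem, it suffices
to show that its Lie algebra is $\mf{g}_x$.

Let $\mf{h}\subset\mf{g}|_Z$ be the annihilator of the horizontal global
sections of all tensor powers of $\mc{P}|_Z$. It is a sub-$F$-isocrystal,
because these spaces of sections are stable under $\varphi$. Since $H$ is
reductive and $\mc{P}$ is self-dual as an isocrystal, the fiber $\mf{h}_z$ is
$\mr{Lie}(H)$. In particular, $\mr{Lie}(H)$ is graded by slopes.

We regard $\mu$ as a $\varphi$-invariant element of $\mf{g}_x$. It normalizes
the semisimple algebra $\mf{h}_z$. So it can be written uniquely as
$\mu_1+\mu_2$, with $\mu_1\in\mf{h}_z$ and $\mu_2$ centralizing $\mf{h}_z$. By
uniqueness, both terms are $\varphi$-invariant. As $H$ is connected, $\mu_2$
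extends to a horizontal $\varphi$-invariant endomorphism of $\mc{P}|_Z$. Let
$\mf{a}$ be the sub-$F$-isocrystal spanned by $\mf{h}$ and $\mu_2$. Then
$\mu\in\gr_0\mf{a}$ and $\mf{a}_z^\flat=\mf{h}_z^\flat$. By Lemma
\ref{subtorus}, $\widehat{Z}_z$ is mapped into $q_x^{-1}(T_S)$, where
$S:=\mf{h}_z^\flat$.

Consider the morphism $\mr{GL}_{n+2}\times Z\to U_k$ given by the action. It is
quasi-finite, since stabilizers are finite and each orbit has finite inverse
image in $Z$. The family of hypersurfaces over its source is isomorphic to the
pull-back of the family over $Z$, by an isomorphism which is the identity over
$\{1\}\times Z$. Hence its completion at $(1,z)$ is a finite morphism which
factors through $q_x^{-1}(T_S)$. It follows that
\begin{equation*}
 \dim q_x^{-1}(T_S)\geq(n+2)^2+1.
\end{equation*}
By (\ref{property}), we get $\dim(\mf{g}_x^{-1}/\mf{h}_z^{-1})<e\leq h$. Lemma
\ref{lie} gives $\mf{h}_z=\mf{g}_x$, and Theorem \ref{main} is proved.
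\qed

\subsection{Applications}
We keep the assumptions of Theorem \ref{main}.

\begin{cor}
\label{tate}
Let $L$ be a finitely generated field of characteristic $p$, and let $X$ be the
hypersurface defined by a form $F\in U^\circ(L)$. Assume that $F$ is not
equivalent under $\mr{GL}_{n+2}(\overline{L})$ to a form with coefficients in
$k$. Put $V:=H^n_{\mr{prim}}(X_{\overline{L}},\mb{Q}_\ell)$.

(i) The Zariski closure of the image of the absolute Galois group of $Lk$ in
$\mr{GL}(V)$ contains $\mr{Sp}(V)$ if $n$ is odd, and $\mr{SO}(V)$ if $n$ is
even.

(ii) The Tate conjecture holds for $X$ over every finite extension of $L$. The
same is true for the power $X^a$, for all $a$ if $n$ is odd, and for
$a<\dim V$ if $n$ is even.
\end{cor}
\begin{proof}
Spread $F$ out to a morphism $Z\to U^\circ_k$, where $Z$ is smooth with
function field $Lk$. It is non-isotrivial by assumption. The Galois group of
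$Lk$ surjects onto the fundamental group of $Z$, so (i) follows from Theorem
\ref{main}.

The cohomology of $X_{\overline{L}}$ is the direct sum of $V$ and the span of
the powers of the hyperplane class. By the K\"unneth formula, that of
$X^a_{\overline{L}}$ is a direct sum of copies of $V^{\otimes b}$ with
$b\leq a$, multiplied by hyperplane classes on the remaining factors. By (i), a
Tate class is invariant under $\mr{Sp}(V)$ or $\mr{SO}(V)$. In the stated
range, classical invariant theory shows that the invariants in $V^{\otimes b}$
are spanned by products of copies of the tensor in $V\otimes V$ dual to the cup
product. This tensor is algebraic, since it differs from the class of the
diagonal of $X$ by a polynomial in hyperplane classes. This proves (ii).
\end{proof}

\begin{rem*}
The assumption on $F$ is necessary for (i), since the geometric Galois action
is finite for a hypersurface which descends to $k$. Our method says nothing
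about the Tate conjecture for such hypersurfaces. It also gives no equations
for the complement of $U^\circ$, which is obtained by a compactness argument.
\end{rem*}

\end{document}
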